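# On the Triviality of $E_8$-Bundles on Surfaces over Finite Fields

Claude

*Autonomous unpublished manuscript*

Harder [H] proved that torsors under a simply connected semisimple group are trivial over the function field of a curve over a finite field. De Jong, He and Starr [JHS] completed the proof of the same statement for surfaces over an algebraically closed field. This paper concerns the function field $F$ of a surface over a finite field. Here nontrivial torsors exist, and one tries to detect them by the *Rost invariant* [GMS], the degree three class attached to the Killing form,
$$r:H^1(F,G)\to H^3(F,\mathbb Q/\mathbb Z(2)).$$
Parimala and Suresh [PS] ask whether $r$ has trivial kernel over these fields. For quasi-split groups not of type $E_8$ there are case-by-case arguments using only the cohomological dimension ([Ga], [CPS, §5]). The split group of type $E_8$ was treated in [CPS] over function fields of $p$-adic curves, by patching, which requires a complete base field.

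We shall prove that for the split group of type $E_8$ the kernel of $r$ over $F$ is trivial, in every characteristic. Equivalently, *every $E_8$-bundle on a smooth projective surface over a finite field is trivial on a dense open set*. Thus $E_8$-torsors over $F$ satisfy the Hasse principle.

As in [JHS], we fibre the surface over $\mathbb P^1$ and study a variety of parabolic reductions on the generic fibre. We show that this variety is rational whenever the bundle is generically trivial. We then prove a Hasse principle for such varieties over $k(t)$, where $k$ is pseudo-algebraically closed. Finally we return to the finite field through quadratic extensions. The plan of finding points by way of a Galois-stable component of a space of sections was used by Tian [T] for complete intersections of low degree.

## 1. Reductions

Throughout, $G$ is the split group of type $E_8$ and $B$ is a Borel subgroup. For a $G$-torsor $E$ we write $G_E$ for its automorphism group.

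### 1.1. Isotropic Forms

We use the following properties of the Rost invariant, valid in all characteristics ([GMS], [Gi]). It commutes with field extension, and for $G$ it is killed by $60$. It restricts to the Rost invariant of any simply connected subgroup given by an irreducible root subsystem. If $E'$ is obtained by twisting $E$ by a class $z\in H^1(F,G_E)$, then $r(E')=r(E)+r(z)$.

**Lemma 1.1.** *Let $E$ be a $G$-torsor over any field. If $r(E)=0$ and $G_E$ is isotropic, then $E$ is trivial.*

*Proof.* The torsor reduces to a proper parabolic subgroup, hence to a Levi subgroup, and by Hilbert 90 to the derived group of the latter. This is a product of groups $SL_n$, which have no nontrivial torsors, and at most one split simply connected group of type $D_4,\dots,D_7$, $E_6$ or $E_7$. For these groups the Rost invariant has trivial kernel over every field, by Garibaldi [Ga] and, in small characteristics, the lifting theorem of [Gi]. ∎

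**Lemma 1.2.** *Let $F$ be an infinite $C_3$ field. If $E$ becomes trivial over a separable quadratic extension $F'/F$, then $G_E$ is isotropic.*

*Proof.* We use a classical construction. The Weil restriction to $F$ of the flag variety of $(G_E)_{F'}$ is rational. So some Borel subgroup over $F'$ is opposite to its Galois conjugate. Their intersection is a maximal $F$-torus, on whose roots the conjugation acts by $-1$.

A subsystem of type $A_4$ therefore gives an $F$-subgroup $SU(h)$, with $h$ a hermitian form of rank $5$ for $F'/F$. The quadratic form $h(x,x)$ has $10>2^3$ variables, so it is isotropic. ∎

### 1.2. Complete Fields

We need two results of [H] on a semisimple group over a global function field. If it is anisotropic, all its factors have type $A$. If it is simply connected, all its torsors are trivial. In good characteristic, a Bruhat–Tits argument for the next lemma is given in [CPS, §5].

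**Lemma 1.3.** *Let $F$ be a complete discretely valued field whose residue field $\kappa$ is a global function field. If $r(E)=0$ and $E$ becomes trivial over a finite unramified extension, then $E$ is trivial.*

*Proof.* The Galois group of an unramified splitting field fixes a point of the building of $G_E$ over that field. The affine Dynkin diagram has no symmetries, so it fixes a vertex $x$.

By unramified descent [BT, §5.1], $x$ gives a smooth integral model of $G_E$. The reductive quotient $M$ of its special fibre is semisimple of inner type, and its diagram is obtained by deleting a node of the affine diagram. Tori of $M$ lift to the model, and the $F$-rank of $G_E$ equals the $\kappa$-rank of $M$. Lemma 1.1 therefore gives:

$(\dagger)$ over every finite separable extension of $\kappa$, the group $M$ is either split or anisotropic.

Suppose $E$ is nontrivial. Then $M$ is anisotropic, so it is isogenous to a product of groups $SL_1(D_i)$. The degrees of the division algebras $D_i$ are
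$$(9),\qquad(2,8),\qquad(2,3,6)\qquad\text{or}\qquad(5,5).$$
These algebras are cyclic, since $\kappa$ is global. In the first case a cubic subfield violates $(\dagger)$. In the next two cases a splitting field of degree $2$ of the quaternion algebra does. So we are in the last case, and by $(\dagger)$ a cyclic extension of degree $5$ which splits $D_1$ also splits $D_2$.

Lift the corresponding maximal torus of $M$ to $T\subset G_E$. It is split by an unramified cyclic extension $F'/F$ of degree $5$, with generator $\sigma$, and $x$ lies in its apartment. The roots of $M$ form a subsystem $A_4+A_4$, and $\sigma$ acts on the cocharacter lattice $X_*$ as a product $w$ of two $5$-cycles.

Take a hyperspecial point as origin of the apartment. Then $X_*$ is the set of hyperspecial points, and $x$ lies in the coweight lattice $X'$ of $A_4+A_4$. We have $[X':X_*]=5$.

The first $A_4$ gives an $F$-subgroup $H=SL_1(D)$, with $D$ of degree $5$. Let $\alpha$ be a coroot of $H$ and $\pi$ a uniformizer of $F$. For $j\in\mathbb Z$, the assignment $\sigma\mapsto\alpha(\pi)^j$ defines a cocycle $z_j$ with values in $(T\cap H)(F')$. The Galois action twisted by $z_j$ fixes the point
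$$x\pm j(1-w)^{-1}\alpha,$$
where the sign depends only on conventions. The vector $(1-w)^{-1}\alpha$ is a coweight of $A_4$ outside its coroot lattice. Its squared length is not an integer, so it generates $X'/X_*$.

Hence for some $j$ the fixed point is hyperspecial. The reductive quotient there has type $E_8$ and is split by [H]. So the twist of $E$ by $z_j$ is trivial, and therefore $r(z_j)=0$.

For $D$ of prime degree, the Rost invariant of $SL_1(D)$ has trivial kernel ([MS], and [Gi] when the degree is the characteristic). So $z_j$ is trivial, and so is $E$, a contradiction. ∎

### 1.3. The Minimal Orbit

Number the simple roots as in Bourbaki, and let $n_i(\beta)$ be the coefficient of $\alpha_i$ in a root $\beta$. Let $Q$ be the maximal parabolic subgroup whose roots satisfy $n_8\le0$. Let $Q'\subset Q$ be the kernel of the fundamental weight $\varpi_8$, and put
$$Z=G/Q'.$$
This is the orbit of a root vector in the Lie algebra. It carries commuting actions of $G$ and $\mathbb G_m=Q/Q'$.

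Let $C$ be a smooth projective geometrically connected curve of genus $g$ over a field $K$, and let $E$ be a $G$-bundle on $C$. For a line bundle $L$, twisting $Z$ by $E$ and $L$ gives a fibration $\mathcal Z\to C$. For a divisor $D\subset C$ étale over $K$, define
$$\Sigma(D,L)=\{\text{sections }s\text{ of }\mathcal Z\ :\ H^1(C,s^*T_{\mathcal Z/C}(-D))=0\}.$$
This is a smooth open subscheme of the scheme of sections, and its formation commutes with extension of $K$. Any point of it gives a reduction of $E$ to $Q$.

Say that a $B$-reduction of $E$ has *height* $\le a$ if the line bundles attached to all the roots have degrees in $[-a,a]$. If $E$ is generically trivial, it has a $B$-reduction, because $G/B$ is proper.

**Proposition 1.4.** *Given $g$ and $a$, there is an integer $m_0$, and for each $m\ge m_0$ an integer $d_0$, with the following property. If $E$ has a $B$-reduction of height $\le a$ over $K$, and if $\deg D=m$ and $\deg L\ge d_0$, then $\Sigma(D,L)$ is geometrically integral and $K$-rational.*

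*Proof.* Following a method of Perrin [P], we present a large open subset of $Z$ as a tower of affine bundles.

Let $P\supset B$ be the parabolic subgroup obtained by deleting $\alpha_1$ and $\alpha_2$. Its Levi subgroup has type $A_6$, with $\alpha_8$ as an end node. Put
$$Z^\circ=PQ/Q'=P/(P\cap Q').$$
The complement of the big cell in $G/Q$ is the closure of $Bs_8Q/Q$. Since $s_8\in P$, the complement of $Z^\circ$ in $Z$ has codimension at least $2$.

Let $R_0$ be the unipotent radical of $P$. For $i=1,2,3$ let $R_i$ be generated by the root groups with $n_1\ge i$, so that $R_3=1$. The quotients $A_i=R_i/R_{i+1}$, $i=0,1,2$, are vector groups of dimensions $21,64,14$, on which $P$ acts linearly. Setting $Z_i=R_i\backslash Z^\circ$, we obtain a $P\times\mathbb G_m$-equivariant tower
$$Z^\circ=Z_3\to Z_2\to Z_1\to Z_0=W\smallsetminus\{0\}.$$
Here $W$ is a $7$-dimensional representation of the Levi subgroup, on which $\mathbb G_m$ acts by scalars.

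The group $A_i$ acts transitively on the fibres of $Z_{i+1}\to Z_i$. Over the base point, the stabilizer is the span of the root spaces with $n_8=0$. Hence the stabilizers form a subbundle $N_i\subset A_i\times Z_i$, and $Z_{i+1}\to Z_i$ is a torsor under the quotient bundle.

The essential point is that *the fibres of $N_i$ span $A_i$*. Indeed, their span is a $P$-submodule. The lowest roots of $A_0,A_1,A_2$ are $\alpha_2$, $\alpha_1$ and the highest root of $E_7$, and each has $n_8=0$. Each $A_i$ is a minuscule module for a group of type $A_6$ or $D_7$, so it is generated under $B$ by its lowest root space, in every characteristic.

Twist all this by the $B$-reduction and by $L$. We get fibrations $\mathcal Z_i\to C$, vector bundles $\mathcal W$ and $\mathcal A_i$ on $C$, and bundles $\mathcal N_i$ and $\mathcal F_i=\mathcal A_i/\mathcal N_i$ on $\mathcal Z_i$. We claim that the following holds over $\overline K$.

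$(*)$ *Let $D'$ be an effective divisor. Let $\Delta$ be a reduced divisor whose degree exceeds a bound depending only on $g$, $a$ and $\deg D'$. Then there is a dense open set $\Omega\subset\prod_{x\in\Delta}(\mathcal Z_i)_x$ such that $H^1(s^*\mathcal F_i(-D'))=0$ for every section $s$ of $\mathcal Z_i$ with $s|_\Delta\in\Omega$.*

By Serre duality, the dual of this $H^1$ consists of the elements of $H=\operatorname{Hom}(\mathcal A_i(-D'),\omega_C)$ which kill $s^*\mathcal N_i$. The bundle $\mathcal A_i$ is filtered by line bundles of bounded degree. So some integer $b$ bounds both $\dim H$ and the number of zeros of any nonzero element of $H$.

Suppose $\deg\Delta>2b$. Let $\Omega$ be the open set of tuples $(z_x)$ such that no nonzero $h\in H$ kills all the fibres $(\mathcal N_i)_{z_x}$. To see that $\Omega$ is nonempty, choose the $z_x$ one at a time. If some $h\ne0$ kills all the fibres chosen so far, take an unused point $x$ with $h(x)\ne0$. By the spanning property there is a $z_x$ whose fibre $h(x)$ does not kill. After at most $b$ steps no such $h$ remains. This proves $(*)$.

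Let $S^\flat$ be the scheme of sections of $\mathcal Z_3$ along which $\mathcal F_0,\mathcal F_1,\mathcal F_2$ all have vanishing $H^1$. Over the locus of sections $s$ of $\mathcal Z_i$ with $H^1(s^*\mathcal F_i)=0$, the lifts to $\mathcal Z_{i+1}$ form a torsor under the vector bundle with fibres $H^0(s^*\mathcal F_i)$. Thus $S^\flat$ is obtained from the vector space $H^0(\mathcal W\otimes L)$ by passing repeatedly to open subsets and to torsors under vector bundles. If it is nonempty, it is geometrically integral and $K$-rational.

Take $m_0>g$, and larger than the bound in $(*)$ for $D'=0$. For every point $x$, the divisor $D-x$ is then linearly equivalent to an effective one. Hence both evaluation maps
$$\Sigma\times C\to\mathcal Z,\qquad \Sigma\to\prod_{x\in D}\mathcal Z_x$$
are smooth, where $\Sigma=\Sigma(D,L)_{\overline K}$. By the first, a general member of any component of $\Sigma$ lies in $\mathcal Z_3$. By the second and $(*)$, it belongs to $S^\flat$. So $\Sigma(D,L)\cap S^\flat$ is dense in $\Sigma(D,L)$ and open in $S^\flat$.

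It remains to show that $\Sigma\ne\emptyset$. Choose reduced divisors $D=D_3\subset D_2\subset D_1\subset D_0$, with $\deg D_i$ exceeding the bound in $(*)$ for $D'=D_{i+1}$. We construct sections $s_i$ of $\mathcal Z_i$ such that
$$H^1(s_i^*T_{\mathcal Z_i/C}(-D_i))=0.$$
If $\deg L$ is large in terms of $g$, $a$ and $\deg D_0$, a general section of $\mathcal W\otimes L$ will do for $s_0$. Given $s_i$, evaluation on $D_i$ is smooth at $s_i$. By $(*)$ we may therefore deform $s_i$ so that also $H^1(s_i^*\mathcal F_i(-D_{i+1}))=0$. Then $s_i$ lifts to $\mathcal Z_{i+1}$, and any lift will do for $s_{i+1}$. Finally $s_3\in\Sigma$. ∎

## 2. Combs and Rational Points

A perfect field $k$ is *pseudo-algebraically closed* (PAC) if every geometrically irreducible $k$-variety has a $k$-point. The $k$-points are then Zariski dense. Algebraic extensions of $k$ are again PAC, and every infinite algebraic extension of a finite field is PAC [FJ, Ch. 11].

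**Theorem 2.1.** *Let $k$ be a perfect PAC field, $K=k(t)$, and $V$ a smooth geometrically integral $K$-variety. Assume that*

*(a) $V$ becomes rational over $\tilde K=\bar k(t)$;*

*(b) $V$ becomes rational over some finitely generated regular extension $K'/K$;*

*(c) $V(K_v)\neq\emptyset$ for every closed point $v$ of $\mathbb P^1_k$.*

*Then $V(K)\ne\emptyset$.*

*Proof.* Put $\Gamma=\operatorname{Gal}(\bar k/k)$, $S=\mathbb P^1_{\bar k}$ and $N=\dim V$. We may assume $N>0$. By (a) there is a dense affine open $U\subset V$, defined over $K$, with an open immersion $\varphi:U_{\tilde K}\to\mathbb A^N_{\tilde K}$. Let
$$\Lambda=\tilde K[U]^*/\tilde K^*,$$
a lattice on which $\Gamma$ acts through a finite quotient.

*Step 1: local data.* Let $w\in S$, and let $y_1,\dots,y_N$ be obtained from the coordinates of $\varphi$ by an invertible affine transformation over the completion $\tilde K_w$. Assigning to a polynomial in the $y_i$ the least order of its coefficients defines a valuation on $\tilde K(V)$. We call it a *Gauss valuation* over $w$, and *standard* if $y=\varphi$.

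A family $(\nu_w)_{w\in S}$ of Gauss valuations, almost all standard, defines a projective bundle $\mathbf P\to S$. It is attached to the vector bundle whose completed stalks are spanned by $1,y_1,\dots,y_N$. Its generic fibre contains $U_{\tilde K}$, and $\nu_w$ is the order of vanishing along the fibre over $w$. We want the family to be $\Gamma$-equivariant and to satisfy
$$c(u):=\sum_w\nu_w(u)=0\qquad\text{for all }u\in\Lambda.\tag{2.1}$$

For almost all $w$, the standard valuations for $\varphi$ and for its finitely many conjugates coincide. So the standard family is equivariant away from finitely many closed points $v$ of $\mathbb P^1_k$.

Let $v$ be any closed point, with uniformizer $\pi$, and let $p\in U(K_v)$. Such a point exists by (c) and the implicit function theorem. Choose local coordinates $x$ at $p$, defined over $K_v$. For $w$ above $v$, there are affine coordinates $y$ with $y=x+O(x^2)$. For $e\gg0$, the functions $y/\pi^e$ are restricted power series in $x/\pi^e$, congruent to $x/\pi^e$ modulo $\pi$.

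The Gauss valuation for $y/\pi^e$ is therefore induced by the Gauss norm in the variables $x/\pi^e$, which are defined over $K_v$. So these valuations, for $w$ above $v$, form an equivariant family. For $e\gg0$ they also satisfy
$$\nu_w(u)=\operatorname{ord}_w u(p)\qquad(u\in\tilde K[U]^*).\tag{2.2}$$
Using them at the finitely many exceptional points $v$, we get an equivariant family. The resulting homomorphism $c:\Lambda\to\mathbb Z$ is $\Gamma$-invariant.

*Step 2: making $c$ vanish.* This is a variant of Harari's formal lemma [Hr]. By (b), some dense open $U'\subset U_{K'}$ is also open in $\mathbb A^N_{K'}$. Let $\mathfrak E$ be the set of prime divisors of $\mathbb P^N_{K'\bar k}$ which do not meet $U'$. The lattice $\Lambda'$ of units of $U'_{K'\bar k}$ modulo constants has a basis indexed by the members of $\mathfrak E$ other than the hyperplane at infinity.

Since $K'/K$ is regular, $\Lambda$ is also the lattice of units modulo constants of $U_{K'\bar k}$. This variety has trivial Picard group. So $\Lambda'/\Lambda$ is the permutation lattice on its prime divisors outside $U'$, and $H^1(\Gamma,\operatorname{Hom}(\Lambda'/\Lambda,\mathbb Z))=0$. Hence $-c$ extends to an invariant homomorphism on $\Lambda'$. Thus
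$$-c=\sum_{D\in\mathfrak E}a_D\operatorname{ord}_D\quad\text{on }\Lambda,$$
with $a_D$ constant on $\Gamma$-orbits. Adding a multiple of the relation $\sum\deg(D)\operatorname{ord}_D=0$, we may assume all $a_D\ge0$. So it suffices to show that, by changing the family over one new point $v$, we can add to $c$ the sum of $\operatorname{ord}_D$ over any one orbit.

Let $Y\to\mathbb P^1_k$ be a smooth morphism with $k(Y)=K'$, with $Y$ small enough that $U'$ and its map to $U$ spread out. Let $k_D$ be the fixed field of the stabilizer of $D$. The closure $\mathcal D$ of $D$ in $Y\times\mathbb P^N$ is geometrically irreducible over $k_D$ and dominates $\mathbb P^1$. Fix a finite $\Gamma$-stable set of units $u_j$ generating $\Lambda$.

Take a general $k$-point of the Weil restriction of $\mathcal D$ to $k$. It gives a point $z\in\mathcal D(k_D)$ such that the conjugates of $b=t(z)$ are distinct. So $b$ defines a closed point $v$ with residue field $k_D$. By generality we may assume:

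- over $v$ the valuations are still standard and vanish on all the $u_j$;
- near $z$, the divisor $\mathcal D$ is smooth and is the whole complement of the spread of $U'$;
- near $z$, each $u_j$ is a unit times a power of the equation of $\mathcal D$.

Choose a formal section of $Y\times\mathbb P^N\to\mathbb P^1$ through $z$, transverse to $\mathcal D$. It gives $p\in U(K_v)$ with $\operatorname{ord}_b u_j(p)=\operatorname{ord}_D u_j$. By (2.2), using $p$ at $v$ changes $c$ as required. We may now assume (2.1).

*Step 3: a model over $k$.* Let $\mathbf P_1=\mathbf P,\dots,\mathbf P_m$ be the conjugates of $\mathbf P$. Let $\overline{\mathcal V}$ be the closure of $U_{\tilde K}$ in their fibre product over $S$. The map $\overline{\mathcal V}\to\mathbf P_i$ is an isomorphism over a largest open set, whose complement has codimension at least $2$. Let $\mathcal V_i$ be the preimage of this open set, and put $\mathcal V=\bigcup\mathcal V_i$.

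Then $\mathcal V$ is quasi-projective, smooth over $S$, and descends to $k$. Its fibres are irreducible, because the fibres of all the $\mathbf P_i$ over $w$ define the same valuation $\nu_w$. A *boundary divisor* is a prime divisor of $\mathcal V$ which dominates $S$ and does not meet $U_{\tilde K}$.

Call a section of $\mathcal V\to S$ *free* if its normal bundle is ample. At a free section the scheme of sections is smooth, and so is evaluation of first order jets at any point of $S$. Hence a general deformation of a free section avoids any given closed set of codimension at least $2$, and meets any given reduced divisor transversally at smooth points.

A *free component* is an irreducible component of the scheme of sections which contains a free section. Its *class* is the list of its intersection numbers with the boundary divisors.

Let $\ell_i$ denote the family of lines in fibres of $\mathbf P_i$ which lie in $\mathcal V_i$. Given a free component $\mathcal M$ and a formal sum $\alpha=\sum a_i\ell_i$ with $a_i\ge0$, consider the combs consisting of a free section in $\mathcal M$ with $a_i$ lines of type $\ell_i$ attached, all in distinct fibres. They form a nonempty irreducible family.

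The handle has ample normal bundle and the teeth have globally generated normal bundles. So the normal bundle of such a comb is globally generated, and its $H^1$ vanishes even after twisting down by two points of the handle. The comb is therefore a smooth point of the Hilbert scheme and deforms to a free section (cf. [GHS, §2]). Thus these combs determine a single free component, which we denote by $\mathcal M+\alpha$.

This operation commutes with $\Gamma$ and is additive on classes. Moreover
$$(\mathcal M+\alpha)+\beta=\mathcal M+(\alpha+\beta).\tag{2.3}$$
Indeed, in a comb of type $\alpha+\beta$ we may smooth the subcomb of type $\alpha$ and carry the other lines along. So that comb lies in the closures of both sides, and it is a smooth point of the Hilbert scheme.

*Step 4: if two free components $\mathcal M,\mathcal M'$ have the same class, then $\mathcal M+n\ell_1=\mathcal M'+n\ell_1$ for $n\gg0$.*

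Since $\mathbf P_1$ is smooth, $\overline{\mathcal V}$ is the blow-up of an ideal $\mathfrak a$ on $\mathbf P_1$ which is trivial on $\mathcal V_1$. Write $\mathfrak a\mathcal O_{\mathcal V}=\mathcal O(-\sum e_DD)$. The divisors $D$ occurring here are boundary divisors disjoint from $\mathcal V_1$. Let $n_D$ be their intersection numbers with $\mathcal M$. These are unchanged on adding $n\ell_1$.

Let $H_1\subset\mathbf P_1$ be the closure of the hyperplane at infinity. Its pullback to $\mathcal V$ is a sum of boundary divisors. So members of $\mathcal M+n\ell_1$ and of $\mathcal M'+n\ell_1$ project to sections of $\mathbf P_1$ of the same $H_1$-degree $d+n$, with $d$ independent of $n$.

Fix $e\ge2$ larger than all the $e_D$. Let $J$ be the variety of tuples of jets of length $e$ of sections of $\mathcal V$, at distinct points of $S$, of which $n_D$ cross $D$ transversally at a smooth point of $\bigcup D$. It is irreducible and independent of $n$.

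Let $I$ be the variety of pairs $(j,s)$, where $j\in J$ and $s$ is a section of $\mathbf P_1$ of degree $d+n$ having the jets induced by $j$. Sections of $\mathbf P_1$ are given by nowhere vanishing sections of twists of a fixed vector bundle on $\mathbb P^1$, and the jet conditions are linear. For $n\gg0$ they are independent for every $j$. So $I$ is open in a projective bundle over $J$, and is irreducible.

For $(j,s)\in I$, the scheme $s^{-1}(V(\mathfrak a))$ has length at least $\sum n_De_D$. Let $I^\circ$ be the open set where equality holds. Over $I^\circ$ these schemes form a relative Cartier divisor, so the universal section lifts to the blow-up $\overline{\mathcal V}$.

A general member of $\mathcal M+n\ell_1$ or of $\mathcal M'+n\ell_1$ is transverse to $\bigcup D$, so it is one of these lifts. Both components therefore lie in the closure of one irreducible family, and they coincide.

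*Step 5: conclusion.* For $d\gg0$, the sections of $\mathbf P_i$ meeting the hyperplane at infinity $H_i$ in degree $d$ form an irreducible family. Its general member is free and lies in $\mathcal V_i$. Let $\mathcal M_i$ be the resulting free component. The group $\Gamma$ permutes the $\mathcal M_i$ as it permutes the $\ell_i$.

Let $D\ne H_i$ be a boundary divisor meeting $\mathcal V_i$. It has an affine equation $u\in\tilde K[U]^*$, of some degree $\delta$. On $\mathbf P_i$,
$$\operatorname{div}(u)=D-\delta H_i+\sum_w\nu_w(u)\,(\mathbf P_i)_w .$$
By (2.1), members of $\mathcal M_i$ meet $D$ in degree $\delta d$. Hence $\mathcal M_i$ has the same class as $d\ell_i$.

Put $\ell=\sum\ell_i$. The components $\mathcal M_i+d(\ell-\ell_i)$ all have the class of $d\ell$. By Step 4 they become equal after adding $n\ell_1$, for some $n$. Adding $n(\ell-\ell_1)$ and using (2.3), we see that
$$\mathcal M_i+d(\ell-\ell_i)+n\ell$$
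is independent of $i$. It is therefore $\Gamma$-stable, and descends to a geometrically irreducible $k$-variety. A general $k$-point of it is a section meeting $U$, that is, a point of $U(K)$. ∎

## 3. Generic Triviality

**Theorem 3.1.** *Let $X$ be a smooth projective geometrically connected surface over a perfect PAC field $k$. A $G$-bundle $E$ on $X$ whose Rost invariant over $k(X)$ vanishes is trivial over $k(X)$.*

*Proof.* After blowing up the base points of a general pencil, we have a morphism $X\to\mathbb P^1_k$ whose generic fibre $C$ is a smooth geometrically connected curve over $K=k(t)$. Call an extension $K_1/K$ *good* if $E$ has a $B$-reduction on $C_{K_1}$.

By [JHS], every $G$-torsor over $\bar k(X)$ is trivial, in any characteristic. So $\tilde K=\bar k(t)$ is good.

Proposition 1.4, applied over $\tilde K$, now shows that $\Sigma_0=\Sigma(D_0,L_0)$ is geometrically integral for suitable $D_0,L_0$ defined over $K$. Its function field $K'$ is a regular extension of $K$. The tautological section reduces $E$ to $Q$ on $C_{K'}$. By Lemma 1.1, $E$ is trivial over $K'(C)$, so $K'$ is good.

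A $B$-reduction over $K'$ spreads out over a dense open subset of $\Sigma_0$, with constant degrees. For almost all $v$, this open subset has smooth geometrically integral reduction at $v$. It then has a $K_v$-point, by the PAC property and Hensel's lemma. So almost all $K_v$ are good, with a common bound on the height.

Next we show that every $K_v$ is good. The bundle $E$ is trivial at closed points of $X$, since their residue fields are PAC.

It is also trivial at the generic point of any curve on $X$ (compare [S]). Indeed, let $C'$ be the normalization of the curve and $k'$ its field of constants. Over $\bar k$ the bundle is generically trivial on $C'$, by Steinberg's theorem. Proposition 1.4 and the PAC property then give a reduction to $Q$ over $k'$. Lemma 1.1 applies, because $H^3(k'(C'),\mathbb Q/\mathbb Z(2))=0$.

Now consider the regular projective curve $\mathcal X=X\times_{\mathbb P^1}\operatorname{Spec}\mathcal O_v$ over the complete valuation ring of $K_v$. We use the patching theorem [HHK, Thm. 3.7]. It says that any finite set of closed points of $\mathcal X$ is contained in a finite set $\mathcal P$ with the following property. A torsor under a connected rational linear group over $K_v(C)$ is trivial if it is trivial over the fraction fields of the completions of $\mathcal X$ at the points of $\mathcal P$ and along the components of the rest of the special fibre.

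Choose $\mathcal P$ so that $E$ is trivial on the reduced special fibre outside $\mathcal P$. By Hensel's lemma $E$ is trivial on all these completions. So $K_v$ is good.

We have shown that one integer $a$ bounds the heights of suitable $B$-reductions over $\tilde K$, over $K'$ and over every $K_v$. Choose $D$ and $L$ over $K$ as in Proposition 1.4 for this $a$. Then $V=\Sigma(D,L)$ is rational over each of these fields, so it satisfies the hypotheses of Theorem 2.1. Hence $V(K)\ne\emptyset$. Thus $E$ reduces to $Q$ over $k(X)$, and it is trivial there by Lemma 1.1. ∎

**Theorem 3.2.** *Let $X$ be a smooth projective connected surface over a finite field, $F$ its function field, and $E$ a torsor over $F$ under the split group of type $E_8$. The following are equivalent:*

*(i) $E$ is trivial;*

*(ii) $r(E)=0$;*

*(iii) $E$ is trivial over the completion $F_v$, for every prime divisor $v$ of $X$;*

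*(iv) $E$ extends to a $G$-bundle on $X$.*

*Proof.* Clearly (i) implies (iv). By [H] and Hensel's lemma, (iv) implies (iii). Kato's theorem [K, Thm. 0.7], which includes the torsion at the characteristic, gives the injectivity of
$$H^3(F,\mathbb Q/\mathbb Z(2))\to\prod_vH^3(F_v,\mathbb Q/\mathbb Z(2)).$$
So (iii) implies (ii).

Assume (ii), and let $\mathbb F_q$ be the field of constants of $X$. By [JHS], $E$ becomes trivial over a finite constant extension of $F$, which is unramified at every $v$. So (iii) holds by Lemma 1.3.

It follows that $E$ extends over every point of codimension one, and hence over the complement of a finite set in $X$ (see [CPS, Lemma 4.1 and the proof of Thm. 4.2]). On a regular surface, torsors under a reductive group extend across closed points [CS, Thm. 6.13]. So (iv) holds.

The field $k=\bigcup_j\mathbb F_{q^{2^j}}$ is perfect and PAC. By Theorem 3.1, $E$ is trivial over $k(X)$, hence over $F_j=\mathbb F_{q^{2^j}}(X)$ for some $j$. Take $j$ minimal. If $j>0$, then $F_j/F_{j-1}$ is a separable quadratic extension of a $C_3$ field. By Lemma 1.2, $G_E$ is isotropic over $F_{j-1}$, and by Lemma 1.1, $E$ is trivial there. This contradicts minimality. So $j=0$, which is (i). ∎

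*Remark.* Since $60\,r(E)=0$, restriction and corestriction give two consequences. First, an $E_8$-torsor over $F$ with a zero-cycle of degree one has a rational point, which answers Serre's question on zero-cycles for this group and these fields. Second, every group of type $E_8$ over $F$ splits over a constant extension of degree $2^a3^b5^c$. Theorem 3.2 concerns the kernel of $r$ for the split group. We do not prove that two anisotropic forms with the same Rost invariant are isomorphic.
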